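# Deterministic Approximation of All Effective Resistances in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Effective resistances are a basic tool in network analysis and graph algorithms. Spielman and Srivastava showed how to approximate all of them with $O(\epsilon^{-2}\log n)$ Laplacian solves and a random projection. Laplacian systems can now be solved deterministically in almost-linear time, but the projection has not been derandomized. To our knowledge, no deterministic subquadratic algorithm approximates all edge resistances of a sparse graph within a constant factor.

We remove the randomness at polylogarithmic cost. Our algorithm makes $\tilde O(\epsilon^{-2})$ Laplacian solves and assigns each vertex a vector of dimension $\tilde O(\epsilon^{-2})$. For every pair of vertices, the squared distance of their vectors is within a factor $1\pm\epsilon$ of their effective resistance. The running time is $m^{1+o(1)}\epsilon^{-2}$ on every graph with polynomially bounded weights. We obtain the same bound for the diagonal of the Laplacian's pseudoinverse, electrical closeness and the Kirchhoff index. The method rests on the fact that currents into a set of pivot vertices form a probability vector. We choose the pivots so that a fixed error-correcting code can take the place of sampling.

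## 1 Introduction

Let $G=(V,E)$ be a weighted graph with $n$ vertices, $m$ edges and Laplacian $\mathbf L$. The effective resistance between $u$ and $v$ is
$$r(u,v)=(\mathbf e_u-\mathbf e_v)^T\mathbf L^\dagger(\mathbf e_u-\mathbf e_v).$$
These numbers determine commute times, the edge marginals of a uniform spanning tree (UST), sampling probabilities for spectral sparsifiers, and several centrality measures. Applications usually need many of them. One Laplacian solve gives one value, but computing all values takes $n$ solves or a matrix inversion.

Randomization removes this bottleneck. Spielman and Srivastava [19] project the electrical flows to $O(\epsilon^{-2}\log n)$ random directions and spend one solve on each. Angriman, Predari, van der Grinten and Meyerhenke [1] need only one solve to approximate $\operatorname{diag}(\mathbf L^\dagger)$ in small-world graphs. They fix a *pivot* vertex and read the currents towards it as probabilities of UST paths, which they estimate by sampling trees.

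Related problems have been derandomized in almost-linear time, among them Laplacian systems [5] and minimum-cost flow [3]. For effective resistances, the best deterministic bounds we know are still $mn^{1+o(1)}$, by $n$ solves, and $O(n^\omega)$, by inversion. Can resistances be approximated deterministically in almost-linear time?

No generic derandomization can achieve this. Suppose a deterministic algorithm makes fewer than $n$ products with a positive definite matrix, and answer them as the identity would. Some unit vector $\mathbf x$ is orthogonal to all queries. Hence $\mathbf I+c\,\mathbf x\mathbf x^T$ gives the same answers for every $c>0$, although its trace is arbitrarily large. A solution has to use the graph structure.

**Contribution and Outline.** We answer the question affirmatively (Theorem 10). Our deterministic algorithm computes a Euclidean embedding with the same guarantee as that of [19]. Its dimension and its number of solves match those of [19] up to logarithmic factors.

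Like [1], we consider currents into pivots, but we sample no trees. The currents into a set of pivots form a probability vector, and the Euclidean norm of a probability vector can be estimated by a fixed linear map. The error of this map is additive. Our main technical contribution is a sequence of pivot sets for which the additive errors are small relative to $r(u,v)$, for all pairs at once.

Section 2 fixes notation and reviews earlier work. Section 3 presents the algorithm, its analysis and its consequences. Section 4 treats inexact solves. All proofs are in Appendix A.

## 2 Preliminaries

### 2.1 Problem Description and Notation

The input is a simple connected graph on $V=\{0,\dots,n-1\}$ with weights (conductances) in $[1,U]$, where $U\le n^{O(1)}$, and an accuracy $1/n\le\epsilon\le 1/2$. We count arithmetic operations, and $\tilde O$ hides powers of $\log n$. Throughout,
$$\ell:=4\lceil\log_2 n\rceil .$$
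Let $J=O(\ell)$ be the number of powers of two in $[1/(4\ell nU),\,4\ell nU]$, and put $\kappa:=40\sqrt{J\ell^5}=O(\ell^3)$.

**Pivot sets.** Let $C\subseteq V$ be nonempty, and let $G/C$ be the graph with $C$ contracted to one vertex.

- $\mathbf G_C$ is the inverse of $\mathbf L[V\setminus C,V\setminus C]$, padded with zeros to size $n\times n$.
- $g_C(u):=\mathbf G_C[u,u]$ is the resistance between $u$ and $C$.
- $r_C(u,v):=(\mathbf e_u-\mathbf e_v)^T\mathbf G_C(\mathbf e_u-\mathbf e_v)$ is the resistance in $G/C$. If $|C|=1$, then $r_C=r$.
- $\mathbf P_C[u,a]$, for $a\in C$, is the probability that the random walk from $u$ first meets $C$ at $a$.
- $\pi_C(u,v)$ is the probability that the walk from $u$ visits $v$ before $C$. It is $0$ if $u\in C$ or $v\in C$.
- $\mathbf S_C$ is the Schur complement of $\mathbf L$ onto $C$. It is again a Laplacian. We write $c_C(a,b)$ for its conductances and $c_C(a,B):=\sum_{b\in B}c_C(a,b)$.

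All nonzero resistances above lie in $[1/(nU),n]$.

**Trees, walks and currents.** We use the following standard facts; see [14, Chapters 2 and 4] and [11].

**(F1)** If a unit current enters at $u$ and $C$ is grounded, then $\mathbf P_C[u,a]$ is the current that leaves at $a$. By Kirchhoff's theorem, it is also the probability that the path from $u$ in the weighted UST of $G/C$ ends at $a$. Each row of $\mathbf P_C$ is a probability vector.

**(F2)** $\mathbf G_C[u,v]=\pi_C(u,v)\,g_C(v)$. The quantities $\pi_C$, $g_C$, $r_C$ and the entries of $\mathbf G_C$ can only decrease when $C$ grows.

**(F3)** If $a\in C$ and $|C|\ge2$, then $\mathbf S_C[a,a]=1/g_{C\setminus\{a\}}(a)$ and $c_C(a,b)=\mathbf S_C[a,a]\,\mathbf P_{C\setminus\{a\}}[a,b]$.

**(F4)** Let $F$ be disjoint from $C$, and put $\mathbf P:=\mathbf P_{C\cup F}[:,F]$ and $\mathbf S:=\mathbf S_{C\cup F}[F,F]$. Then
$$\mathbf S^{-1}=\mathbf G_C[F,F],\qquad \mathbf G_C[:,F]=\mathbf P\mathbf S^{-1},\qquad \mathbf G_C=\mathbf G_{C\cup F}+\mathbf P\mathbf S^{-1}\mathbf P^T .$$
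Since $\mathbf S^{-1}$ is entrywise nonnegative, $\mathbf S\mathbf 1\ge s\mathbf 1$ with $s>0$ implies $\mathbf S^{-1}\mathbf 1\le\mathbf 1/s$.

**Solves.** A *solve* is the solution of a Laplacian system in some $G/C$. Multiplying a vector by $\mathbf G_C$, $\mathbf P_C$, $\mathbf P_C^T$ or $\mathbf S_C$ takes one solve and $O(m)$ further operations. We treat solves as exact until Section 4, where we implement them with the following result.

**Theorem 1** (Chuzhoy et al. [5]). *For a connected graph with polynomially bounded weights, a vector $\mathbf b\perp\mathbf 1$ and $0<\eta\le1/2$, one can deterministically compute $\tilde{\mathbf x}$ with $\|\tilde{\mathbf x}-\mathbf L^\dagger\mathbf b\|_{\mathbf L}\le\eta\|\mathbf L^\dagger\mathbf b\|_{\mathbf L}$ in time $m^{1+o(1)}\log(1/\eta)$.*

### 2.2 Related Work

**Randomized Resistance Estimation.** Besides [1, 19], there are algorithms based on approximate Schur complements [7] and on short cycle decompositions [4]. The latter estimates all edge resistances in time $m^{1+o(1)}\epsilon^{-1.5}$. We do not improve the dependence on $\epsilon$ of these randomized methods. Recent dynamic data structures for resistances [10, 17] are randomized as well.

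**Deterministic Methods.** The derandomized Johnson–Lindenstrauss transform [9] needs its input vectors explicitly, and here these are the unknown electrical flows. The almost-linear-time sparsifiers of [5] lose a factor $n^{o(1)}$. The derandomization in [15] saves space but takes polynomial time. Deterministic probing [2, 20] estimates a diagonal well when the off-diagonal entries decay in a known pattern. We construct a basis with a suitable form of decay in every graph.

**Bounds in $\ell_1$.** Li and Sachdeva [12] and Dwaraknath, Karmarkar and Sidford [8] express resistances in expanders through vectors of small $\ell_1$ norm. The latter compress these vectors with a randomized sketch, and their work is the closest to ours. Schild, Rao and Srivastava [18] prove that electrical flows in general graphs have small $\ell_1$ norm on average. Liu, Peng and Yang [13] use this to obtain many leverage scores from one solve. We need a bound for every pair of vertices.

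We borrow two further tools. Elimination of diagonally dominant blocks comes from sparsified Cholesky factorization [11]. Deterministic sketches with $\ell_1$ error come from DeVore [6] and Nelson, Nguyễn and Woodruff [16].

## 3 Approximation Algorithm

### 3.1 Overview

The algorithm combines four steps.

1. We pass from the pivot set $V$, for which $\mathbf G_V=\mathbf 0$, to a single pivot. At each level we *release* a set $F$ of pivots. By (F4), $r(u,v)$ is a sum of quadratic forms, one per level, in the currents that reach $F$.

2. We evaluate each form with the following known sketch. One of its rows can be applied to the currents of all vertices simultaneously, by solves.

   **Lemma 2** ([6, 16]). *For $0<\delta<1$ there is an explicit matrix $\mathbf A$ with $n$ columns and $O(\ell^2/\delta^2)$ rows such that $\big|\|\mathbf A\mathbf z\|_2^2-\|\mathbf z\|_2^2\big|\le\delta\|\mathbf z\|_1^2$ for all $\mathbf z$. Each row can be generated in time $\tilde O(n)$.*

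3. The sketch fails when current spreads thinly over $F$. Consider the center of a star whose $D$ leaves are pivots. Its currents have $\ell_1$ norm $1$, but its resistance to the leaves is only $1/D$, which the error $\delta$ overwhelms. We therefore turn a few such centers into pivots before releasing $F$.

4. Finding the centers requires rough resistances to the current pivot set. We obtain these from the levels already built.

### 3.2 Effective Resistance Approximation from Pivot Sets

The following definition says when a release is safe. Put
$$\operatorname{corr}_C(u,a):=\sqrt{\pi_C(u,a)\,\pi_C(a,u)} .$$
By (F2),
$$\mathbf G_C[u,a]=\operatorname{corr}_C(u,a)\sqrt{g_C(u)\,g_C(a)}. \tag{1}$$

**Definition 3.** A pair $(F,C)$ of disjoint sets with $C\neq\emptyset$ is *admissible* if:

- **(A1)** for every $a\in F$, the walk from $a$ meets $C$ before $F\setminus\{a\}$ with probability at least $2/\ell$;
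- **(A2)** for every $u\in V$, $\sum_{a\in F}\operatorname{corr}_C(u,a)\le\kappa$.

A *pivot sequence* is a sequence $V=C_0,C_1,\dots,C_t$ in which every pair $(C_i\setminus C_{i+1},C_{i+1})$ is admissible.

Because we add centers, the sets $C_i$ need not be nested. Both conditions survive the addition of pivots, so we can restore nestedness afterwards.

**Lemma 4.** *If $C_0,\dots,C_t$ is a pivot sequence, then so is $T_0\supseteq\dots\supseteq T_t$, where $T_i:=\bigcup_{j\ge i}C_j$.*

An admissible pair gives an $\ell_1$ bound on the scale of the resistance itself.

**Lemma 5.** *For an admissible pair $(F,C)$ there is a matrix $\mathbf Z\in\mathbb R^{F\times V}$ such that, for all $u,v$ and $\mathbf b=\mathbf e_u-\mathbf e_v$,*
$$\|\mathbf Z\mathbf b\|_2^2=(1\pm\epsilon/4)\,\mathbf b^T(\mathbf G_C-\mathbf G_{C\cup F})\mathbf b,\qquad \|\mathbf Z\mathbf b\|_1\le 6\ell^{3/2}\kappa^2\sqrt{r_C(u,v)} .$$
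*Its columns indexed by $C$ are zero. Multiplying a vector by $\mathbf Z^T$ takes $\tilde O(1)$ solves.*

Summing over the levels and applying Lemma 2 yields an embedding.

**Proposition 6.** *Given a pivot sequence $C_0,\dots,C_t$ with $t=O(\ell^3)$, one can compute with $\tilde O(\epsilon^{-2})$ solves vectors $\mathbf y_v$ of dimension $\tilde O(\epsilon^{-2})$ such that $\mathbf y_v=\mathbf 0$ for $v\in C_t$ and*
$$\|\mathbf y_u-\mathbf y_v\|_2^2=(1\pm\epsilon/2)\,r_{C_t}(u,v)\qquad\text{for all }u,v\in V.$$
*In particular, $\|\mathbf y_u\|_2^2$ approximates $g_{C_t}(u)$.*

### 3.3 Pivot Selection

The Schur complements are dense, and we access them only through solves. The bits of the vertex numbers suffice to find sets that satisfy (A1).

**Lemma 7.** *Let $|C|\ge2$. With $O(\ell)$ solves one can partition $C$ into at most $\ell/2$ classes and compute numbers $\omega(a)$ such that every $a$ in a class $K$ satisfies*
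$$\mathbf S_C[a,a]\le\ell\,\omega(a)\qquad\text{and}\qquad c_C(a,C\setminus K)\ge2\,\omega(a).$$

For (A2), inject a unit current at each vertex of $F$. With pivot set $X$, the resulting potential is
$$\mathbf h_X:=\mathbf G_X\mathbf 1_F .$$
The next lemma keeps this potential low on a set $W$ of possible centers, using few new pivots. It starts with all of $W$ as pivots and repeatedly releases those that absorb little current.

**Lemma 8.** *Let $C'\ne\emptyset$, $F$ and $W$ be pairwise disjoint, let $\beta\ge1$, and suppose that $g_{C'}(u)\le\Gamma$ for all $u\in W$. With $O(\ell^3)$ solves one can find $A\subseteq W$ with $|A|\le|F|/\beta$ and*
$$\mathbf h_{C'\cup A}[u]\le2\beta\ell^3\Gamma\qquad\text{for all }u\in W .$$

We apply Lemma 8 once for each resistance scale. This gives one level of the sequence.

**Lemma 9.** *Let $|C|\ge2$, and let numbers $\hat g(u)\in[g_C(u)/2,\,2g_C(u)]$ be given for all $u$. With $O(\ell^4)$ solves one can find a set $C^+$ such that $(C\setminus C^+,C^+)$ is admissible and $|C^+|\le\big(1-\frac1{\ell J}\big)|C|$.*

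### 3.4 Algorithm Analysis

Algorithm 1 in Appendix A.1 alternates Proposition 6, at constant accuracy, with Lemma 9 until one pivot remains. It then applies Proposition 6 at accuracy $\epsilon$.

**Theorem 10.** *Let $G$ be a connected graph with polynomially bounded weights. Algorithm 1 deterministically computes vectors $\mathbf y_v$ of dimension $\tilde O(\epsilon^{-2})$ such that*
$$(1-\epsilon)\,r(u,v)\le\|\mathbf y_u-\mathbf y_v\|_2^2\le(1+\epsilon)\,r(u,v)\qquad\text{for all }u,v\in V .$$
*It uses $\tilde O(\epsilon^{-2})$ solves and $\tilde O(m\epsilon^{-2})$ further operations. With the solver of Theorem 1, the total time is $m^{1+o(1)}\epsilon^{-2}$.*

Each resistance query then takes time $\tilde O(\epsilon^{-2})$. So all edge resistances, and hence all UST marginals, are approximated within the same total time.

**Remark 11.** The proof also gives a structural statement. Use the full power series in Lemma 5 and stack the matrices of all levels. The result is a matrix $\mathbf Z$ with $n-1$ rows such that every pair $u,v$ satisfies
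$$\|\mathbf Z(\mathbf e_u-\mathbf e_v)\|_2=\sqrt{r(u,v)},\qquad \|\mathbf Z(\mathbf e_u-\mathbf e_v)\|_1=\tilde O\big(\sqrt{r(u,v)}\big).$$

### 3.5 Generalizations

**The Diagonal of the Pseudoinverse.** For a pivot $u$, one solve gives the column $\mathbf L^\dagger[:,u]$. As in [1], the diagonal then follows from
$$\mathbf L^\dagger[v,v]=r(u,v)-\mathbf L^\dagger[u,u]+2\,\mathbf L^\dagger[u,v]. \tag{2}$$
Cancellation can spoil a relative error bound here. It does not if the pivot has a nearly minimal diagonal entry, and such a pivot can be found with $O(\log n)$ solves.

**Proposition 12.** *All diagonal entries of $\mathbf L^\dagger$ can be approximated deterministically within a factor $1\pm\epsilon$ in time $m^{1+o(1)}\epsilon^{-2}$.*

**Electrical Centralities.** The electrical farness of $v$ is $n\mathbf L^\dagger[v,v]+\operatorname{tr}(\mathbf L^\dagger)$, and the Kirchhoff index is $n\operatorname{tr}(\mathbf L^\dagger)$; see [1]. Both are positive combinations of diagonal entries. Proposition 12 therefore gives relative approximations of the Kirchhoff index and of all electrical closeness values, with no assumption on the diameter.

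## 4 Inexact Solves and Parallelization

Only vertex sets are passed from one level to the next, so numerical errors do not accumulate over the levels. Within a level, every test leaves a constant factor of slack.

**Lemma 13.** *There is a constant $c$, depending only on the exponent in the bound on $U$, for which the following holds. If each solve uses Theorem 1 with $\eta=n^{-c}$, then Lemmas 7–9 remain valid, and Proposition 6 remains valid with $\epsilon$ in place of $\epsilon/2$.*

The rows of a sketch can be processed independently. Algorithm 1 thus has only polylogarithmically many sequential rounds of solves, and its other operations have polylogarithmic depth. Any faster or parallel deterministic Laplacian solver carries over directly.

## 5 Conclusions

Randomness is not needed to approximate all effective resistances in almost-linear time. A suitable sequence of pivot sets reduces the problem to $\tilde O(\epsilon^{-2})$ Laplacian solves, and the factor $m^{o(1)}$ in the running time comes from the solver alone.

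The result is theoretical. Our unoptimized analysis gives dimension $O(\epsilon^{-2}\log^{41}n)$, and we report no experiments. Reducing this exponent is one natural next step. Another is to derandomize the sampling step of spectral sparsification, for which we compute the probabilities but not the sample.

## Appendix A: Algorithmic Details and Omitted Proofs

### A.1 The Algorithm in More Detail

The routines `Sketch`, `Classes` and `Thin` are those of Proposition 6, Lemma 7 and Lemma 8. Algorithm 2 implements Lemma 9.

```
Algorithm 1: Embed(G, ε)
1  C_0 ← V;  t ← 0
2  while |C_t| > 1:
3      y ← Sketch(C_0, ..., C_t; accuracy 1/2)
4      ĝ(u) ← ‖y_u‖² for all u
5      C_{t+1} ← NextPivots(C_t, ĝ);  t ← t + 1
6  return Sketch(C_0, ..., C_t; accuracy ε)

Algorithm 2: NextPivots(C, ĝ)
1  (classes, ω) ← Classes(C)
2  F ← a largest subset of one class on which 1/ρ ≤ ω < 2/ρ
       for a common power of two ρ
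3  C' ← C \ F
4  mark u as attached if the sketch of Lemma 2, with δ = 1/10,
       gives ‖P_C[u,F]‖² an estimate above 1/2
5  for each power of two γ ≤ ρ/(88ℓ²) for which W_γ is nonempty, where
       W_γ = { u ∉ C : u is not attached and γ/2 < ĝ(u) ≤ γ }:
6      A_γ ← Thin(C', F, W_γ; β = 2J)
7  return C' together with all sets A_γ
```

### A.2 Proof of Lemma 2

Choose a prime $p\in[\ell/\delta,\,2\ell/\delta]$. For a vertex $a$, let $f_a\in\mathbb F_p[X]$ be the polynomial whose coefficients are the bits of $a$. Index the rows by $\mathbb F_p^2$. Column $a$ has the entry $p^{-1/2}$ in each row $(x,f_a(x))$ and is zero elsewhere.

The columns are unit vectors. Two distinct polynomials agree in fewer than $\ell$ points, so distinct columns have inner product in $[0,\delta]$. Therefore
$$\big|\|\mathbf A\mathbf z\|_2^2-\|\mathbf z\|_2^2\big|\le\delta\sum_{a\ne b}|\mathbf z[a]|\,|\mathbf z[b]|\le\delta\|\mathbf z\|_1^2 .\qquad\square$$

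### A.3 Proof of Lemma 4

Let $(F,C)$ be admissible, let $C^*\supseteq C$, and let $F^*\subseteq F\setminus C^*$. A walk from $a\in F^*$ that meets $C$ before $F\setminus\{a\}$ also meets $C^*$ before $F^*\setminus\{a\}$. So $(F^*,C^*)$ satisfies (A1). By (F2), $\operatorname{corr}_{C^*}\le\operatorname{corr}_C$, so it also satisfies (A2).

Apply this with $C^*=T_{i+1}\supseteq C_{i+1}$ and $F^*=T_i\setminus T_{i+1}\subseteq C_i\setminus C_{i+1}$. $\square$

### A.4 Proof of Lemma 5

**Construction.** Let $\mathbf S=\mathbf S_{C\cup F}[F,F]$. One solve gives its row sums $(\mathbf S\mathbf 1)[a]=c_{C\cup F}(a,C)$. Let $\omega(a)$ be three quarters of this row sum. We use only that it lies between half of the row sum and all of it. Put $\boldsymbol\Omega:=\operatorname{diag}(\omega)$.

By (A1) and (F3), $\mathbf S[a,a]\le\ell\,\omega(a)$. The matrix $\mathbf S-\operatorname{diag}(\mathbf S\mathbf 1)$ is a Laplacian, and $\mathbf S$ is diagonally dominant. Hence
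$$\boldsymbol\Omega\preceq\mathbf S\preceq2\ell\,\boldsymbol\Omega .$$
Taking inverses and using (F4), we obtain
$$\omega(a)\,g_C(a)\le1\qquad(a\in F). \tag{3}$$

The symmetric matrix
$$\mathbf N:=\mathbf I-\tfrac1{2\ell}\,\boldsymbol\Omega^{-1/2}\mathbf S\,\boldsymbol\Omega^{-1/2}$$
is entrywise nonnegative, and its eigenvalues lie in $[0,1-\frac1{2\ell}]$. Write $\sqrt{1-x}=1-\sum_{j\ge1}\alpha_jx^j$, where $\alpha_j\ge0$ and $\sum_j\alpha_j=1$. Let $f$ be this series truncated at degree $k=\lceil2\ell\ln(12\sqrt{2\ell}/\epsilon)\rceil$. On $[0,1-\frac1{2\ell}]$ we have
$$0\le f(x)-\sqrt{1-x}\le x^k\le\tfrac{\epsilon}{12}\sqrt{1-x}. \tag{4}$$
Define
$$\mathbf Z:=\sqrt{2\ell}\;f(\mathbf N)\,\boldsymbol\Omega^{1/2}\,\mathbf G_C[F,:] .$$
Its columns indexed by $C$ vanish. A product with $\mathbf Z^T$ takes $k$ products with $\mathbf S$ and one with $\mathbf G_C$.

**The $\ell_2$ estimate.** Put $\boldsymbol\varphi:=\mathbf G_C[F,:]\,\mathbf b$. By (4),
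$$\|\mathbf Z\mathbf b\|_2^2=(1\pm\epsilon/4)\,\boldsymbol\varphi^T\mathbf S\boldsymbol\varphi .$$
By (F4), $\boldsymbol\varphi^T\mathbf S\boldsymbol\varphi=\mathbf b^T(\mathbf G_C-\mathbf G_{C\cup F})\mathbf b$.

**The $\ell_1$ estimate.** Entrywise,
$$|f(\mathbf N)|\le\sum_{j\ge0}\mathbf N^j=2\ell\,\boldsymbol\Omega^{1/2}\,\mathbf G_C[F,F]\,\boldsymbol\Omega^{1/2}.$$
By (1) and (3), the $(a,a')$ entry on the right is at most $2\ell\operatorname{corr}_C(a,a')$. By (A2), each column sum is at most $2\ell\kappa$. Thus
$$\|\mathbf Z\mathbf b\|_1\le(2\ell)^{3/2}\kappa\,\|\boldsymbol\Omega^{1/2}\boldsymbol\varphi\|_1 . \tag{5}$$

To bound the last norm, make $v$ an additional pivot. Let $C_v:=C\cup\{v\}$. Then
$$\mathbf G_C[a,u]=\mathbf G_{C_v}[a,u]+\mathbf G_C[a,v]\,\pi_C(u,v).$$
This is (F4) if $v\notin C$, and it is trivial otherwise. Since $\pi_C(u,v)\le1$,
$$\boldsymbol\varphi[a]=\mathbf G_C[a,u]-\mathbf G_C[a,v]\le\mathbf G_{C_v}[a,u].$$
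Equations (1) and (3), together with the monotonicity in (F2), now give
$$\sqrt{\omega(a)}\,\boldsymbol\varphi[a]\le\operatorname{corr}_C(u,a)\sqrt{g_{C_v}(u)} .$$
Moreover, $g_{C_v}(u)=r_{C_v}(u,v)\le r_C(u,v)$. By (A2), the positive entries of $\boldsymbol\Omega^{1/2}\boldsymbol\varphi$ therefore sum to at most $\kappa\sqrt{r_C(u,v)}$. Exchanging $u$ and $v$ gives the same bound for the negative entries. Substituting into (5) proves the claim, since $2\cdot2^{3/2}<6$. $\square$

### A.5 Proof of Proposition 6

If $t=0$, take all vectors to be zero. Otherwise pass to the nested sequence of Lemma 4, which has $T_0=V$ and $T_t=C_t$. Let $\mathbf Z_i$ be the matrix of Lemma 5 for $(T_i\setminus T_{i+1},T_{i+1})$, padded with zero rows to have $n$ rows. Let $\mathbf A$ be the matrix of Lemma 2 for
$$\delta=\frac{\epsilon}{144\,t\,\ell^3\kappa^4}.$$
Define
$$\mathbf y_v:=(\mathbf A\mathbf Z_0\mathbf e_v,\dots,\mathbf A\mathbf Z_{t-1}\mathbf e_v).$$
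This vector is zero for $v\in C_t$. One product with $\mathbf Z_i^T$ gives one coordinate of all vectors $\mathbf y_v$. There are $O(t\ell^2/\delta^2)=\tilde O(\epsilon^{-2})$ coordinates.

Let $\mathbf b=\mathbf e_u-\mathbf e_v$. The quadratic forms in Lemma 5 are nonnegative and telescope. Since $\mathbf G_V=\mathbf 0$,
$$\sum_i\|\mathbf Z_i\mathbf b\|_2^2=(1\pm\epsilon/4)\,r_{C_t}(u,v).$$
As $r_{T_{i+1}}\le r_{C_t}$, applying $\mathbf A$ changes this sum by at most
$$\delta\sum_i\|\mathbf Z_i\mathbf b\|_1^2\le36\,\delta\,t\,\ell^3\kappa^4\,r_{C_t}(u,v)=\tfrac\epsilon4\,r_{C_t}(u,v).\qquad\square$$

### A.6 Proof of Lemma 7

For a bit position $i$ and $s\in\{0,1\}$, let $C_{i,s}$ be the set of pivots whose $i$-th bit is $s$. For $a\in C_{i,s}$, the entry of $\mathbf S_C\mathbf 1_{C_{i,s}}$ at $a$ equals $c_C(a,C\setminus C_{i,s})$. So $O(\ell)$ solves give $\ell/4$ such numbers for each $a$.

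Every other pivot differs from $a$ in some bit. Hence the largest of these numbers is at least $4\mathbf S_C[a,a]/\ell$. Assign $a$ to a class $(i,s)$ that attains it, and let $\omega(a)$ be one third of it. The class $(i,s)$ is contained in $C_{i,s}$, so both inequalities follow. $\square$

### A.7 Proof of Lemma 8

Start with $A=W$, so that $\mathbf h_{C'\cup A}$ vanishes on $W$. While $|A|>|F|/\beta$, perform the following round with $X:=C'\cup A$.

1. Compute the absorbed currents $\mathbf q:=\mathbf P_X^T\mathbf 1_F$. Call $x\in A$ *light* if $\mathbf q[x]\le3\beta$.
2. Apply Lemma 7 to $X$. Let $D$ be a largest set of light vertices that lie in one class.
3. Remove $D$ from $A$.

We use only that every $x\in A$ with $\mathbf q[x]\le2\beta$ is light, and that light vertices have $\mathbf q[x]\le4\beta$.

By (F1), the entries of $\mathbf q$ are nonnegative and sum to $|F|$. So fewer than $|A|/2$ of them exceed $2\beta$, and therefore $|D|\ge|A|/\ell$. Thus there are at most $1+\ell\ln n\le\ell^2$ rounds, each with $O(\ell)$ solves.

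Let $\mathbf S:=\mathbf S_X[D,D]$. By Lemma 7, (F3) and $C'\subseteq X\setminus\{x\}$, its row sum at $x\in D$ is
$$c_X(x,X\setminus D)\ge\frac{2\,\mathbf S_X[x,x]}{\ell}=\frac{2}{\ell\,g_{X\setminus\{x\}}(x)}\ge\frac2{\ell\,\Gamma}.$$
By (F4) and (F1), entrywise,
$$\mathbf h_{X\setminus D}-\mathbf h_X=\mathbf P_X[:,D]\,\mathbf S^{-1}\mathbf q[D]\le4\beta\cdot\frac{\ell\,\Gamma}2\,\mathbf 1 .$$
Summing over at most $\ell^2$ rounds proves the bound. $\square$

### A.8 Proof of Lemma 9

We follow Algorithm 2. Let $A:=\bigcup_\gamma A_\gamma$, so that $C^+=C'\cup A$. The sets $W_\gamma$ avoid $C$, so $C\setminus C^+=F$.

**The released set.** The values $\omega(a)$ fall into at most $J$ dyadic ranges. Hence $|F|\ge2|C|/(\ell J)$. Put $\mathbf S:=\mathbf S_C[F,F]$. By Lemma 7, every $a\in F$ satisfies
$$c_C(a,C')\ge2\omega(a)\ge2/\rho,\qquad \mathbf S[a,a]\le\ell\,\omega(a)\le2\ell/\rho .$$
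In particular $C'\neq\emptyset$ and $c_C(a,C')/\mathbf S[a,a]\ge2/\ell$. By (F3), this is (A1) for $(F,C')$, which implies (A1) for $(F,C^+)$. Facts (F2)–(F4) also give
$$\mathbf S^{-1}\mathbf 1\le\rho\mathbf 1,\qquad \mathbf h_{C'}\le\rho\mathbf 1,\qquad g_{C'}(a)\ge\frac\rho{2\ell}\quad(a\in F). \tag{6}$$

**Resistances after the release.** Let $\mathbf p_u:=\mathbf P_C[u,F]$, viewed as a column vector. Then $\|\mathbf p_u\|_1\le1$, and by (F4),
$$g_{C'}(u)=g_C(u)+\mathbf p_u^T\mathbf S^{-1}\mathbf p_u . \tag{7}$$
Line 4 takes one product with $\mathbf P_C$ per row of the sketch, so $O(\ell^2)$ solves in total. By Lemma 2, an attached vertex has $\|\mathbf p_u\|_2^2\ge1/3$, and any other vertex has $\|\mathbf p_u\|_2^2\le0.64$. In particular, all vertices of $F$ are attached.

If $u$ is attached, keep only the diagonal of the nonnegative matrix $\mathbf S^{-1}$ in (7). With (6), this gives
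$$g_{C'}(u)\ge\frac\rho{6\ell}. \tag{8}$$

Now let $u\notin C$ be unattached, so that $\mathbf p_u[a]\le0.8$ for all $a\in F$. By (F3), the conductance between $u$ and $b\in C$ in $\mathbf S_{C\cup\{u\}}$ is $\mathbf P_C[u,b]/g_C(u)$. Eliminating $u$ therefore adds conductance $\mathbf P_C[u,a]\,\mathbf P_C[u,b]/g_C(u)$ between distinct $a,b\in C$. Summing over $b\ne a$ gives, for $a\in F$,
$$\frac{\mathbf p_u[a]\,(1-\mathbf p_u[a])}{g_C(u)}\le\mathbf S[a,a]\le\frac{2\ell}\rho .$$
Hence $\|\mathbf p_u\|_\infty\le10\,\ell\,g_C(u)/\rho$. By (6) and (7),
$$g_{C'}(u)\le g_C(u)+\|\mathbf p_u\|_\infty\,\mathbf p_u^T\mathbf S^{-1}\mathbf 1\le11\,\ell\,g_C(u).$$
For $u\in W_\gamma$ we conclude that
$$\frac\gamma4\le g_{C'}(u)\le22\,\ell\gamma\le\frac\rho{4\ell}. \tag{9}$$

**The new pivots.** By (9), Lemma 8 applies to $W_\gamma$ with $\Gamma=22\ell\gamma$ and $\beta=2J$. At most $J$ of these sets are nonempty. Thus the calls take $O(\ell^4)$ solves and return $|A|\le|F|/2$ vertices in total. This gives
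$$|C^+|\le|C|-|F|/2\le\Big(1-\frac1{\ell J}\Big)|C| .$$

We claim that
$$\mathbf h_{C^+}[u]\le352\,J\ell^4\,g_{C'}(u)\qquad\text{for all }u\notin C'. \tag{10}$$
If $u\in W_\gamma$, then Lemma 8 and (F2) give $\mathbf h_{C^+}[u]\le88J\ell^4\gamma$, and (10) follows from (9). Any other $u\notin C'$ is attached or has $\hat g(u)>\rho/(176\ell^2)$. In both cases $g_{C'}(u)\ge\rho/(352\ell^2)$, by (8) or by $g_{C'}\ge g_C\ge\hat g/2$. Then (10) follows from $\mathbf h_{C^+}[u]\le\mathbf h_{C'}[u]\le\rho$.

The new pivots are also far from $F$. For $a\in F$, facts (F4) and (F2) and the bound (9) give
$$g_{C'}(a)-g_{C^+}(a)=\sum_{x\in A}\mathbf P_{C^+}[a,x]\,\mathbf G_{C'}[a,x]\le\sum_{x\in A}\mathbf P_{C^+}[a,x]\,g_{C'}(x)\le\frac\rho{4\ell}.$$
Together with (6), this shows that $g_{C^+}(a)\ge\rho/(4\ell)$.

**Condition (A2).** For $u\in C^+$ the sum in (A2) is zero. For $u\notin C^+$, fact (F2) yields
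$$\sum_{a\in F}\pi_{C^+}(u,a)=\sum_{a\in F}\frac{\mathbf G_{C^+}[u,a]}{g_{C^+}(a)}\le\frac{4\ell\,\mathbf h_{C^+}[u]}\rho$$
and
$$\sum_{a\in F}\pi_{C^+}(a,u)\le\sum_{a\in F}\pi_{C'}(a,u)=\frac{\mathbf h_{C'}[u]}{g_{C'}(u)}\le\frac\rho{g_{C'}(u)} .$$
By the Cauchy–Schwarz inequality and (10),
$$\sum_{a\in F}\operatorname{corr}_{C^+}(u,a)\le\sqrt{\frac{4\ell\,\mathbf h_{C^+}[u]}{g_{C'}(u)}}\le\sqrt{1408\,J\ell^5}\le\kappa .\qquad\square$$

### A.9 Proof of Lemma 13

The nonzero Laplacian eigenvalues of every $G/C$ lie between $n^{-O(1)}$ and $n^{O(1)}$. So Theorem 1 evaluates each product with $\mathbf G_C$, $\mathbf P_C$, $\mathbf P_C^T$ or $\mathbf S_C$ up to an error of $\eta\,n^{O(1)}$ times the norm of the input.

Apart from the evaluation of $f(\mathbf N)$, only a constant number of such products are composed. In that evaluation, the errors of the $k=\tilde O(1)$ products merely add up, because $\|\mathbf N\|_2\le1$. All intermediate vectors have norm $n^{O(1)}$. Hence every number computed for a given collection of vertex sets has additive error at most $\eta\,n^{O(1)}$.

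These numbers are used as follows.

- In Lemma 7, the largest cut value is at least $4/(\ell n)$. Both required inequalities have a slack factor of at least $4/3$.
- In Lemma 5, the row sums are at least $2/(\ell n)$. Any $\omega(a)$ between half of the row sum and all of it is allowed.
- In Lemma 8, we test against $3\beta$, but the proof uses only the bounds $2\beta$ and $4\beta$.
- In Lemma 9, an exact test gives the bounds $0.4$ and $0.6$, but the proof uses only $1/3$ and $0.64$. The dyadic ranges are defined by the computed values of $\omega$ and $\hat g$ themselves.
- In Proposition 6, we set $\mathbf y_v=\mathbf 0$ for $v\in C_t$. All nonzero resistances are at least $1/(nU)$, and $\epsilon\ge1/n$. The numerical error thus fits into the remaining relative error $\epsilon/2$.

Every use is valid once $c$ is large enough. $\square$

### A.10 Proof of Theorem 10

We show by induction that $C_0,\dots,C_t$ is always a pivot sequence. Given such a sequence, Proposition 6 with accuracy $1/2$ provides $\hat g(u)\in[g_{C_t}(u)/2,\,2g_{C_t}(u)]$. Lemma 9 then extends the sequence by one set.

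Each extension shrinks the pivot set by a factor of at least $1-1/(\ell J)$ and keeps it nonempty. So the loop ends with a single pivot after $O(\ell J\log n)=O(\ell^3)$ iterations. It uses $\tilde O(1)$ solves in total.

For a single pivot, $r_{C_t}=r$. The last call to Proposition 6 therefore gives the embedding with $\tilde O(\epsilon^{-2})$ solves. Each solve is accompanied by $\tilde O(m)$ other operations. By Lemma 13, all of this holds for the solver of Theorem 1, at cost $m^{1+o(1)}$ per solve. $\square$

### A.11 Proof of Proposition 12

Write $\lambda(v):=\mathbf L^\dagger[v,v]$, which lies in $[1/(4nU),\,n]$. Compute the embedding with accuracy $\epsilon/40$. (The proofs above allow any accuracy that is at least $n^{-O(1)}$.) Since $\mathbf L^\dagger$ is positive semidefinite, $r(u,v)\le2\lambda(u)+2\lambda(v)$. So for any pivot $u$, one sufficiently accurate solve and Equation (2) give estimates with
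$$|\hat\lambda(v)-\lambda(v)|\le\tfrac\epsilon{10}\big(\lambda(u)+\lambda(v)\big)\qquad\text{for all }v. \tag{11}$$

Start with any pivot $u$. If some $v$ has $\hat\lambda(v)<\lambda(u)/2$, then (11) and $\epsilon\le1/2$ give $\lambda(v)\le\frac34\lambda(u)$. In that case make $v$ the pivot and repeat. This happens $O(\log n)$ times.

When it stops, (11) gives $\lambda(u)\le3\lambda(v)$ for every $v$. Both implications have enough slack to absorb the numerical error in the computed value of $\lambda(u)$. The error in (11) is now at most $0.4\,\epsilon\,\lambda(v)$ for every $v$. $\square$
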